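\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem 3.6}
\newtheorem*{introB}{Theorem 4.3}
\newtheorem*{introC}{Theorem 5.3}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ca}{\operatorname{Cap}}
\newcommand{\avg}[1]{\frac1{|#1|}\int_{#1}}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}

\title[The Loewner--Nirenberg problem for sub-Laplacians]{On existence and uniqueness in the Loewner--Nirenberg problem for sub-Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the number of complete conformal metrics of scalar curvature $-1$ on an arbitrary domain of a closed Riemannian, CR, quaternionic contact or octonionic contact manifold. The number is zero, one or infinite. Existence is decided by a Wiener test, which extends Labutin's theorem for the round sphere. Uniqueness is decided by a second capacity test, stated in terms of a class of small sets that comes from the problem of nonnegative curvature. The uniqueness criterion, and the failure of uniqueness for certain Cantor sets of critical dimension, appear to be new even on the round sphere. The proofs apply to all equiregular sub-Laplacians.
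\end{abstract}

\maketitle

\section{Introduction}

This paper is about the singular Yamabe problem on arbitrary domains. Our starting point is the work of Ma and Qing \cite{MQ}. In a polarizable Carnot group of homogeneous dimension $Q$, they showed that a compact set at which the potential of a measure defines a complete metric has Hausdorff dimension at most $\frac{Q-2}2$. From this they deduced the CR, quaternionic and octonionic versions of the estimate of Schoen and Yau \cite{SY} for nonnegative scalar curvature.

The other side of the problem, that of negative curvature, goes back to Loewner and Nirenberg \cite{LN}. It asks which domains carry a complete conformal metric of scalar curvature $-1$, and when there is only one such metric. We give a necessary and sufficient condition for each. The two sides turn out to be linked, because the small sets that arise for nonnegative curvature govern uniqueness for negative curvature.

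Let $M$ be a closed connected manifold with a smooth volume $dv$ and a smooth sub-Riemannian metric on a bracket generating distribution $H$. We assume that $H$ is equiregular, of homogeneous dimension $Q\ge3$. The Riemannian case $H=TM$ is included. Let $\nabla$ be the horizontal gradient, $\Delta=\operatorname{div}\nabla$ the sub-Laplacian and $d$ the control distance. Put
$$
a=\frac{Q-2}2,\qquad q=\frac{Q+2}{Q-2}=1+\frac2a,\qquad p=\frac q{q-1}=\frac{Q+2}4 .
$$
Throughout, $\Omega\subsetneq M$ is a nonempty connected open set, $K=M\setminus\Omega$, and $R\in C^\infty(M)$ is arbitrary. We study nonnegative solutions of
\begin{equation}\label{main}
-\Delta u+Ru+u^q=0\quad\text{in }\Omega .
\end{equation}
A function $u\geq0$ on $\Omega$ is \emph{complete} if $\int_\gamma u^{1/a}ds=\infty$ for every horizontal curve $\gamma:[0,1)\to\Omega$ that leaves every compact subset of $\Omega$.

Let $G$ be the Green operator of $L=-\Delta+1$, and define
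$$
\Ca(E)=\inf\Big\{\int f^p\,dv:\ f\ge0,\ Gf\ge1\text{ on }E\Big\}.
$$
Our first result settles existence.

\begin{introA}
Equation \eqref{main} has a complete solution if and only if
\begin{equation}\label{wiener}
\int_0^1\Big(\frac{\Ca(K\cap B(z,r))}{r^a}\Big)^{1/a}\frac{dr}r=\infty\quad\text{for every }z\in K .
\end{equation}
\end{introA}

Call a Borel set \emph{negligible} if it is null for every finite measure $\mu$ whose Wolff potential $\int_0^1(r^{-a}\mu(B(x,r)))^{1/a}\frac{dr}r$ is bounded in $x$. Negligible sets have dimension at most $a$. The polar sets considered in \cite{MQ} are negligible, in every Carnot group (Proposition \ref{polar}). In $\mathbb R^n$ the negligible sets are those of zero Bessel capacity $C_{1+2/n,\,n/2}$ \cite{HW}. This is the capacity that Karakhanyan \cite{Ka} found for complete scalar flat metrics. Our main result is the following.

\begin{introB}
Assume \eqref{wiener}. Then \eqref{main} has exactly one complete solution if and only if
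\begin{equation}\label{unique}
\Ca\big((K\cap O)\setminus E\big)=\Ca(K\cap O)\quad\text{for all open $O$ and all negligible $E$.}
\end{equation}
Otherwise it has infinitely many.
\end{introB}

Both conditions hold if $K$ has positive upper density, in some dimension greater than $a$, at each of its points (Corollary \ref{hausdorff}). No regularity or uniformity is needed for this. For example, a domain in a closed Riemannian $3$-manifold has exactly one complete conformal metric of scalar curvature $-1$ whenever its complement has no one-point components. On the other hand, every $M$ contains a Cantor set of dimension $a$ for which \eqref{wiener} holds and uniqueness fails (Proposition \ref{cantor}). In geometric terms we obtain

\begin{introC}
Let $M$ be a closed connected Riemannian manifold of dimension at least three, strictly pseudoconvex CR manifold, quaternionic contact manifold or octonionic contact manifold. The number of complete conformal metrics, or contact forms, of scalar curvature $-1$ on $\Omega$ is zero if \eqref{wiener} fails, one if \eqref{wiener} and \eqref{unique} hold, and infinite otherwise. All three cases occur on every such $M$.
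\end{introC}

In the Riemannian case, existence and uniqueness for smooth $K$ were studied in \cite{LN,AM,Maz}, and less regular sets in \cite{Fi}. For the round sphere, Theorem \ref{existence} is due to Labutin \cite{La2}. Our Section \ref{capest} follows the scheme of his estimates \cite{La1,La2}, which use the test functions of Baras and Pierre \cite{BP}. We replace Euclidean rays by curves obtained from the Poincar\'e inequality. Thus we do not need the horizontal polar coordinates used in \cite{MQ} and in its sequel \cite{MQ2}. Marcus and V\'eron \cite{MV2} proved uniqueness of solutions that blow up at the boundary, under a thickness assumption on the complement, and we use their convexity argument from \cite{MV1}. We know of no earlier criterion for the uniqueness of complete solutions on arbitrary domains.

The main new step is Proposition \ref{dominate}. It says that a complete solution lies above every solution generated by a measure on $K$ with bounded Wolff potential. Lemma \ref{small} gives the opposite phenomenon. On a negligible set, measures of arbitrarily small mass and energy produce arbitrarily large distances, outside a set of small capacity.

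Section 2 contains the potential theory. Existence is proved in Section 3 and uniqueness in Section 4. Section 5 gives criteria in terms of Hausdorff measures, the Cantor set, and the geometric applications.

\section{On potentials and capacities for sub-Laplacians}

\subsection{Notation and known estimates}
Measures are nonnegative and finite, $|E|$ is the volume of $E$, and $B(x,r)$ is an open ball. Let $r_0=4\operatorname{diam}M$ and $r_j=2^{-j}r_0$. We write
$$
B_j(x)=B(x,r_j),\qquad A_j(x)=B_j(x)\setminus B_{j+1}(x).
$$
Sums run over $j\ge0$ unless stated otherwise. We use the following known facts.

\begin{itemize}
\item[(A1)] $|B(x,r)|\approx r^Q$ for $0<r\le r_0$ \cite{NSW}.
\item[(A2)] $\int_B|F-F_B|\le Cr\int_B|\nabla F|$ for Lipschitz $F$ and balls $B$ of radius $r$, where $F_B$ is the mean \cite{Je}.
\item[(A3)] The Green function of $L$ is symmetric and smooth off the diagonal. It satisfies $G(x,y)\approx d(x,y)^{2-Q}$ and $|\nabla_xG(x,y)|\le Cd(x,y)^{1-Q}$. The same holds for $-\Delta+\lambda$ with any constant $\lambda>0$ \cite{NSW,SC,JS}.
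\item[(A4)] The interior regularity theory and the Harnack inequality hold \cite{RS,CDG}. If $u\ge0$ and $\Delta u\ge0$ in $B=B(x,r)$, then $u(x)\le C\avg{B}u$.
\end{itemize}

Let $I_\alpha\mu(x)=\int d(x,y)^{\alpha-Q}d\mu(y)$ for $\alpha=1,2$, and let $\mathcal M$ be the maximal operator. Then
\begin{equation}\label{dyadic}
I_\alpha\mu(x)\approx\sum_j r_j^{\alpha-Q}\mu(B_j(x)).
\end{equation}
By (A1), the classical inequalities of Hardy--Littlewood, Sobolev and Hedberg hold with their usual proofs \cite{AH,He}. For $f\geq0$ and $t>1$ they read
\begin{equation}\label{hls}
\|\mathcal Mf\|_t\le C\|f\|_t,\qquad \|I_\alpha f\|_{s}\le C\|f\|_t\ \ \Big(\frac1s=\frac1t-\frac\alpha Q>0\Big),\qquad (I_1f)^2\le C\,I_2f\,\mathcal Mf .
\end{equation}
Put $\tau=\max\{1,1/a\}$. Since $\tau<\frac Q{Q-2}$, Minkowski's inequality gives
\begin{equation}\label{local}
\Big(\avg{B}(I_2\mu)^\tau\Big)^{1/\tau}\le Cr^{2-Q}\mu(M)
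\end{equation}
for every ball $B$ of radius $r\le r_0$. We also use the elementary inequality
\begin{equation}\label{conv}
\sum_i\Big(\sum_j2^{-\epsilon|i-j|}b_j\Big)^t\le C_{\epsilon,t}\sum_jb_j^t\qquad(b_j\ge0,\ \ \epsilon,t>0).
\end{equation}

\subsection{Integral inequalities and horizontal curves}
For a measure $\mu$ let
$$
\phi_j(x)=r_j^{-a}\mu(B_j(x)),\qquad W\mu(x)=\sum_j\phi_j(x)^{1/a}.
$$
Thus $W\mu$ is a discrete form of the Wolff potential in the introduction. We call $\int(G\mu)^qdv$ the \emph{energy} of $\mu$. The first estimate below is Wolff's inequality \cite{HW}.

\begin{lemma}\label{wolff}
For every measure $\mu$,
$$
\int(G\mu)^qdv\approx\int\sum_j\phi_j^{2/a}d\mu,\qquad I_1\big((G\mu)^{1/a}\big)\le C\,W\mu .
$$
\end{lemma}

\begin{proof}
Let $t_j=r_j^{-a}\phi_j$ and $S_j=\sum_{i\le j}t_i$, so that $G\mu\approx\sum t_j$. If $y\in B_j(x)$ and $i\le j$, then $B_i(y)\subset B_{i-1}(x)$. Hence
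$$
S_j(y)\le Cr_j^{-a}b_j(x),\qquad\text{where } b_j=\sum_{i\le j}2^{-a(j-i)}\phi_i .
$$
We have $(\sum t_j)^q\le q\sum t_jS_j^{2/a}$. By Fubini's theorem, $\int t_jS_j^{2/a}dv\le C\int b_j^{2/a}d\mu$. Now \eqref{conv} gives the upper bound for the energy. For the lower bound, write the energy as $\int G((G\mu)^{2/a})d\mu$. Then use \eqref{dyadic} and the fact that $G\mu\ge cr_j^{-a}\phi_j(x)$ on $B_j(x)$.

On $B_j(x)$ we have $G\mu\le CS_j+CI_2(\mu|_{B_{j-1}(x)})$. By \eqref{local},
$$
r_j^{1-Q}\int_{B_j(x)}(G\mu)^{1/a}\le Cb_j(x)^{1/a}.
$$
Summing over $j$ gives the second estimate.
\end{proof}

The next lemma is a form of the known relation between Poincar\'e inequalities and families of curves \cite{Ke}.

\begin{lemma}\label{curve}
Let $g:M\to[0,\infty]$ be lower semicontinuous, and let $I_1g(z)<\infty$. Then there is a rectifiable horizontal curve $\gamma$ that starts at $z$, does not return to $z$, and satisfies $\int_\gamma g\,ds<\infty$.
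\end{lemma}

\begin{proof}
We may assume $g\ge1$. Since $g\in L^1$, there is $y\ne z$ with $I_1g(y)<\infty$. Take continuous functions $g_n\ge1$ increasing to $g$. Let $F_n(x)$ be the infimum of $\int_\gamma g_n\,ds$ over horizontal curves from $z$ to $x$. Then $F_n$ is Lipschitz and $|\nabla F_n|\le g_n$. Applying (A2) on the balls $B_j(x)$ and summing, we get $|F_n(x)-(F_n)_M|\le CI_1g(x)$ for every $x$. Hence $F_n(y)\le C(I_1g(z)+I_1g(y))$ for all $n$.

Almost minimizing curves from $z$ to $y$ therefore have bounded length, and a subsequence converges uniformly to a curve $\gamma$. By lower semicontinuity, $\int_\gamma g_m\,ds$ is bounded independently of $m$. Let $m\to\infty$, and discard the part of $\gamma$ before its last visit to $z$.
\end{proof}

\subsection{Capacity and negligible sets}
We use the general theory of $L^p$ capacities for lower semicontinuous kernels \cite[\S\S2.3, 2.5]{AH}. It gives the following facts.
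\begin{itemize}
\item $\Ca$ is countably subadditive and continuous along increasing unions. On Borel sets it is the supremum of its values on compact subsets.
\item A set of capacity zero lies in $\{Gf=\infty\}$ for some $f\ge0$ with $\|f\|_p$ as small as we wish.
\item Every compact set $F$ carries a \emph{capacitary measure} $\mu$. Its mass and its energy equal $\Ca(F)$, and $G((G\mu)^{q-1})\le1$ on its support.
\end{itemize}
Taking $f=Cr^{-2}1_{B(x,r)}$ shows that $\Ca(B(x,r))\le Cr^a$. By H\"older's inequality,
\begin{equation}\label{masscap}
\mu(M)\le\Ca(E)\quad\text{if $\mu$ is carried by $E$ and its energy is at most $\mu(M)$.}
\end{equation}
We call $\mu$ \emph{tame} if, for every Borel set $E$, the energy of $\mu|_E$ is at most $\mu(E)$. This is so if $G((G\mu)^{q-1})\le1$ holds $\mu$-almost everywhere. In particular, capacitary measures are tame.

\begin{definition}
Let $\D$ be the set of measures $\mu$ with $\sup_MW\mu<\infty$. A Borel set $E$ is \emph{negligible} if $\mu(E)=0$ for all $\mu\in\D$. We put
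$$
\Ca_*(A)=\inf\{\Ca(A\setminus E):E\text{ negligible}\}.
$$
\end{definition}

The set $\D$ is a convex cone, is closed under restriction, and contains $dv$. Its elements have finite energy by Lemma \ref{wolff}. The set function $\Ca_*$ is countably subadditive. By Frostman's lemma \cite{Ho}, negligible sets have Hausdorff dimension at most $a$.

\begin{proposition}\label{polar}
Let $\mu$ be a measure and $S$ a Borel set. Suppose that $\int_\gamma(G\mu)^{1/a}ds=\infty$ for every nonconstant rectifiable horizontal curve that starts in $S$. Then $S$ is negligible, and so $\dim_{\cH}S\le\frac{Q-2}2$.
\end{proposition}

\begin{proof}
By Lemmas \ref{wolff} and \ref{curve}, $W\mu=\infty$ on $S$. Let $\sigma\in\D$. By the Vitali covering lemma, $\sup_r\mu(B(x,r))/\sigma(B(x,5r))$ is finite for $\sigma$-almost every $x$. At such points $W\mu(x)<\infty$. Hence $\sigma(S)=0$.
\end{proof}

This proof uses only (A1), (A2) and the bound $G\approx d^{2-Q}$ on bounded sets. It therefore applies to compactly supported measures in any Carnot group. With completeness tested on rectifiable curves, this is \cite[Theorem 3.4]{MQ} without the assumption of polarizability.

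\begin{lemma}\label{duality}
Every Borel set $A$ carries a measure $\mu\in\D$ with energy at most $\mu(M)$ and with $\mu(M)\ge2^{-p}\Ca_*(A)$.
\end{lemma}

\begin{proof}
We may assume that $A$ is not negligible. The potentials $G\mu$ of probability measures $\mu\in\D$ carried by $A$ form a convex subset of $L^q$. Its distance $\delta$ from $0$ is positive, since $G\ge c>0$. By the Hahn--Banach theorem there is $f\ge0$ with $\|f\|_p\le1/\delta$ and $\int Gf\,d\mu\ge1$ for all these $\mu$. Then $A\cap\{Gf<1\}$ is negligible, so $\Ca_*(A)\le\delta^{-p}$. Choose one such $\mu$ with $\|G\mu\|_q\le2\delta$ and multiply it by $(2\delta)^{-p}$.
\end{proof}

\section{On the existence of complete solutions}

Solutions are always nonnegative. By (A4), on each component of its domain a solution is either zero or positive and smooth, and locally bounded families of solutions are precompact. We use the method of sub- and supersolutions in its standard form: between a locally Lipschitz subsolution $\underline u\geq0$ and supersolution $\overline u\ge\underline u$ there is a solution. One obtains it by monotone iteration on an exhaustion of the domain.

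\subsection{The model equation}
In this subsection and the next, $R=1$, so the equation is
\begin{equation}\label{model}
Lu+u^q=0 .
\end{equation}
Kato's inequality holds on $M$ in the following form. If $w,f\in L^1$ and $\mu$ is a measure, then
\begin{equation}\label{kato}
Lw\le f+\mu\quad\Longrightarrow\quad Lw_+\le f1_{\{w>0\}}+\mu .
\end{equation}
Indeed, let $P_t=e^{-tL}$, and let $\Phi$ be smooth and convex, with $\Phi=0$ on $(-\infty,0]$ and $\Phi'\le1$. Then $L\Phi(P_tw)\le\Phi'(P_tw)P_tf+P_t\mu$. Let $t\to0$, and then let $\Phi'$ increase to $1_{(0,\infty)}$.

For each measure $\mu$ of finite energy there is a unique $u_\mu\geq0$ in $L^q$ with $Lu_\mu+u_\mu^q=\mu$ on $M$. To find it, solve with the smooth data $P_t\mu$. These solutions lie between $0$ and $G\mu$ and are precompact in $L^1$, so we may let $t\to0$. Inequality \eqref{kato} gives uniqueness and comparison. In particular $u_\mu$ increases with $\mu$, and
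\begin{equation}\label{basic}
G\mu-G\big((G\mu)^q\big)\le u_\mu\le G\mu,\qquad u_{\mu+\nu}\le u_\mu+u_\nu .
\end{equation}

Every solution of \eqref{model} outside a compact set $F$ satisfies the Keller--Osserman bound
\begin{equation}\label{KO}
u(x)\le C\,d(x,F)^{-a}.
\end{equation}
To see this, let $\rho=G(\cdot,x)^{1/(2-Q)}$. By (A3), $\rho\approx d(\cdot,x)$, $|\nabla\rho|\le C$ and $|\Delta\rho|\le C/\rho$. For $r=c\,d(x,F)$, a function of $\rho/r$ gives a cutoff $\psi$ supported off $F$, with $\psi(x)=1$ and $r|\nabla\psi|+r^2|\Delta\psi|\le C$. For large $C'$, the function $C'(r\psi)^{-a}$ is a supersolution on $\{\psi>0\}$ that is infinite on the boundary. The maximum principle gives \eqref{KO}.

There is a largest solution $U_F$ on $M\setminus F$, and
\begin{equation}\label{subadd}
U_{F\cup F'}\le U_F+U_{F'} .
\end{equation}
Indeed, let $\chi\ge0$ be smooth and positive on $F$. Small multiples of $t^{1/q}$ times a bump function are subsolutions for the data $t\chi$. So $u_{t\chi}\to\infty$ locally uniformly on $\{\chi>0\}$ as $t\to\infty$. Off the support of $\chi$, the limit of $u_{t\chi}$ is a solution by \eqref{KO}, and it dominates every solution on $M\setminus F$ by the maximum principle. Shrinking the support of $\chi$ to $F$ gives $U_F$. Then \eqref{subadd} follows from \eqref{basic}.

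\subsection{Estimates by capacity}\label{capest}
Fix an integer $k\ge2p+1$. To each nonnegative $f\in L^p$ we associate
$$
\eta=(1-Gf)_+^k .
$$

\begin{lemma}\label{test}
\textup{(a)} If $\lambda$ has finite energy, then
$$
\frac12\int u_\lambda^q\eta\,dv-C\|f\|_p^p\le\int\eta\,d\lambda\le3\int u_\lambda^q\eta\,dv+C\|f\|_p^p+|M| .
$$
\textup{(b)} If $f$ is smooth and $Gf>1$ on a compact set $F$, then for every ball $B$ of radius $r\le r_0$,
$$
\Big(\avg{B}(U_F\eta)^\tau\Big)^{1/\tau}\le Cr^{2-Q}\|f\|_p^p .
$$
\end{lemma}

\begin{proof}
Let $f$ be smooth and put $V=Gf$. Then $\Delta V=V-f$ and $V+f\le C\mathcal Mf$. By \eqref{hls}, $|\nabla V|^2\le C\mathcal Mf$ where $V\le1$. Since $k-2\ge k/q$, we obtain
$$
|\nabla\eta|\le C\eta^{1/q}I_1f,\qquad|\Delta\eta|\le C\eta^{1/q}\mathcal Mf .
$$
Thus for any $u\ge0$,
\begin{equation}\label{young}
\int u|\Delta\eta|\le\frac12\int u^q\eta+C\|f\|_p^p .
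\end{equation}
Testing the equation for $u_\lambda$ with $\eta$ gives (a) for smooth $f$. In general, take smooth $f_n\geq0$ with $f_n\to f$ in $L^p$. Then $Gf_n\to Gf$ in $L^1(dv)$ and in $L^1(\lambda)$, and (a) follows by dominated convergence.

In (b), $\eta$ vanishes near $F$. Let $u=U_F$. Testing \eqref{model} with $\eta$ and using \eqref{young}, we get $\int u^q\eta+\int u|\Delta\eta|\le C\|f\|_p^p$. By H\"older's inequality and \eqref{hls},
$$
\|u\nabla\eta\|_{Q/(Q-1)}\le C\|u\eta^{1/q}\|_q\|f\|_p\le C\|f\|_p^p .
$$
Since $L(u\eta)=-u^q\eta+u\Delta\eta-2\operatorname{div}(u\nabla\eta)$, (A3) gives
$$
u\eta\le CI_2(u|\Delta\eta|)+CI_1(u|\nabla\eta|).
$$
Apply \eqref{local} to the first term. The second term has $L^{Q/(Q-2)}$ norm at most $C\|f\|_p^p$ by \eqref{hls}.
\end{proof}

\begin{lemma}\label{upper}
There is $c_0>0$ with the following property. Let $F$ be compact, $r\le r_0$ and $\Ca(F)<m\le c_0r^a$. Then there is a smooth $f\ge0$ with $\|f\|_p^p\le Cm$, such that $Gf>1$ on $F$ and $Gf\le\frac14$ outside the $2r$-neighborhood of $F$. Moreover, for every compact $F$ and every $x\notin F$,
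\begin{equation}\label{far}
U_F(x)\le C\Ca(F)\,d(x,F)^{2-Q}.
\end{equation}
\end{lemma}

\begin{proof}
Take $f_0\geq0$ with $Gf_0\ge1$ on $F$ and $\|f_0\|_p^p<m$. By H\"older's inequality, the part of $f_0$ at distance at least $r/2$ from a point contributes at most $C(mr^{-a})^{1/p}$ to the potential there. Let $f_1$ be $4f_0$ restricted to the $r/2$-neighborhood of $F$. If $c_0$ is small, then $Gf_1\ge2$ on $F$. By compactness, $G(\min\{f_1,n\})>\frac32$ on $F$ for large $n$. Approximate $\min\{f_1,n\}$ in $L^Q$ by a smooth $f\ge0$ supported in the $r$-neighborhood of $F$. The potentials then converge uniformly. The bound outside the $2r$-neighborhood follows from the same H\"older estimate.

For \eqref{far}, let $r=d(x,F)/4$. If $\Ca(F)\ge c_0r^a$, use \eqref{KO}. Otherwise take $f$ as above, so that $\eta\ge(3/4)^k$ on $B(x,2r)$. By (A4) and Lemma \ref{test}(b), $U_F(x)\le Cr^{2-Q}m$. Let $m$ decrease to $\Ca(F)$.
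\end{proof}

Decompose $K$ along the closed annuli about $x\in\Omega$. Then \eqref{subadd} and \eqref{far} give
\begin{equation}\label{sumupper}
U_K(x)\le C\sum_jr_j^{2-Q}\Ca(K\cap B_j(x)).
\end{equation}
The lower bound rests on an estimate for iterated potentials of the type in \cite{KV,La1}.

\begin{lemma}\label{lower}
Let $\mu=\sum\mu_j$ be a finite sum, where $\mu_j$ is carried by $A_j(x)$ and has energy at most $m_j=\mu_j(M)$. Then
$$
u_\mu(x)\ge c\sum_jr_j^{2-Q}m_j .
$$
In particular, if $\mu$ is tame, then $u_\mu\ge c\,G\mu$ off the support of $\mu$.
\end{lemma}

\begin{proof}
Let $t_j=r_j^{2-Q}m_j$ and $T=\sum t_j\approx G\mu(x)$. By \eqref{masscap}, $m_j\le Cr_j^a$, and so $r_j^2t_j^{q-1}\le C$. On $B_i(x)$ we have $G\mu\le\sum_{j\ge i-1}G\mu_j+C\sum_{j\le i}t_j$. By \eqref{dyadic} and \eqref{conv},
\begin{align*}
G\big((G\mu)^q\big)(x)&\le C\sum_ir_i^{2-Q}\Big(\sum_{j\ge i-1}m_j^{1/q}\Big)^q+C\sum_ir_i^2\Big(\sum_{j\le i}t_j\Big)^q\\
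&\le C\sum_jt_j+C\sum_jr_j^2t_j^q\le CT .
\end{align*}
Now \eqref{basic} gives $u_\mu(x)\ge u_{\epsilon\mu}(x)\ge(c\epsilon-C\epsilon^q)T$ for $0<\epsilon<1$. Fix a small $\epsilon$.
\end{proof}

Suppose that $\mu$ is a tame measure on $K$ and that $u\ge u_\mu$ in $\Omega$. Let $\gamma$ be a horizontal curve in $\Omega$ that tends to $z\in K$. It crosses $A_j(z)$ for all $j\ge j_0$, where $j_0$ depends only on $\gamma$. For these $j$, Lemma \ref{lower} gives
\begin{equation}\label{length}
\int_{\gamma\cap A_j(z)}u^{1/a}ds\ge c\,\big(r_j^{-a}\mu(B_j(z))\big)^{1/a}.
\end{equation}

\subsection{First consequences of completeness}
Now let $R$ be arbitrary, and let $u$ be a solution of \eqref{main} for which $u+1$ is complete. By the Hopf--Rinow theorem for length spaces, the distance $\varrho$ from a base point in the metric $(u+1)^{1/a}ds$ is proper on $\Omega$. The functions $\xi_n=\min\{1,(2-\varrho/n)_+\}$ are therefore Lipschitz with compact support in $\Omega$, and
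\begin{equation}\label{cutoff}
\xi_n\uparrow1,\qquad|\nabla\xi_n|\le\tfrac1n(u+1)^{1/a}.
\end{equation}

\begin{lemma}\label{super}
Let $u$ solve \eqref{main}, with $u+1$ complete. For $N>0$ let $u_N=\min\{u,N\}$ in $\Omega$ and $u_N=N$ on $K$. Then, in the sense of distributions on all of $M$,
$$
-\Delta u_N\ge-(Ru+u^q)1_{\{u<N\}} .
$$
Moreover $\inf_\Omega u\ge c\int_Mu_1\,dv>0$, where $c$ does not depend on $u$. In particular $u$ is complete.
\end{lemma}

\begin{proof}
Let $w=N-u_N$ and $b=(Ru+u^q)1_{\{u<N\}}$. Both are bounded, and $-\Delta w\le b$ in $\Omega$. Where $w>0$ we have $|\nabla\xi_n|\le C_N/n$, and $\nabla w=0$ almost everywhere else in $\Omega$. Testing with $w\xi_n^2$ shows that $\nabla w\in L^2(\Omega)$. So for $0\le\varphi\in C^\infty(M)$,
$$
-\int w\Delta\varphi=\lim_n\int\nabla(w\xi_n)\cdot\nabla\varphi=\lim_n\int\nabla w\cdot\nabla(\xi_n\varphi)\le\int b\varphi .
$$
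This is the first assertion. It implies $(-\Delta+\lambda)u_1\ge0$ on $M$, where $\lambda=1+\sup|R|$. Hence $u_1$ is the potential, for $-\Delta+\lambda$, of a measure of mass $\lambda\int u_1$. By (A3), $u_1\ge c\int u_1$. Finally $u\not\equiv0$, because constants are not complete.
\end{proof}

\begin{lemma}\label{reduce}
Let $R,R'\in C^\infty(M)$. For every solution $u$ of \eqref{main} with coefficient $R$, there is a solution $u'$ with coefficient $R'$ such that
$$
C^{-1}(u+1)\le u'+1\le C(u+1).
$$
Here $C$ does not depend on $u$. If $u$ is complete, then so is $u'$.
\end{lemma}

\begin{proof}
Choose $N$ so that $(\sup|R|+\sup|R'|)\,t\le\frac12t^q$ for $t\ge N$. If $w=u-N$, then $(-\Delta+R')w\le-\frac12w^q$ where $w>0$. If $w=u+N$, then $(-\Delta+R')w\ge-2w^q$. So $2^{-a/2}(u-N)_+$ is a subsolution and $2^{a/2}(u+N)$ is a supersolution for $R'$. Take $u'$ between them. The last assertion follows from Lemma \ref{super}.
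\end{proof}

\subsection{The Wiener test}

\begin{theorem}\label{existence}
Equation \eqref{main} has a complete solution if and only if \eqref{wiener} holds.
\end{theorem}

\begin{proof}
By Lemma \ref{reduce} we may take $R=1$. Put $c_j=r_j^{-a}\Ca(K\cap B_j(z))$. The integral in \eqref{wiener} diverges exactly when $\sum c_j^{1/a}$ does.

\emph{Sufficiency.} Suppose that a curve leaves every compact subset of $\Omega$ and has finite length for $(U_K+1)^{1/a}ds$. Then it is rectifiable, so it tends to some $z\in K$. For each $j$, apply \eqref{length} with the capacitary measure of $K\cap\overline{B_{j+1}(z)}$. The length is at least $c\sum_{j\geq j_0}c_{j+1}^{1/a}=\infty$, a contradiction. So $U_K+1$ is complete, and $U_K$ is complete by Lemma \ref{super}.

\emph{Necessity.} Suppose that $\sum c_j^{1/a}<\infty$ at some $z\in K$. Let
$$
K_j=K\cap\{r_{j+1}\le d(\cdot,z)\le r_j\}.
$$
Choose $e_j>0$ with $\Ca(K_j)<e_jr_j^a$ and $\sum e_j^{1/a}<\infty$. For all $j\ge J$, with $J$ large, Lemma \ref{upper} applies to $K_j$ with $r=r_j/16$. It gives smooth functions $f_j$, with potentials $V_j$ and cutoffs $\eta_j$, such that
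$$
\|f_j\|_p^p\le Ce_jr_j^a,\qquad V_j>1\text{ on }K_j,\qquad\{V_j>\tfrac14\}\subset\{r_j/4<d(\cdot,z)<2r_j\}.
$$
Let $K'=K\setminus B_J(z)$. By \eqref{far}, the largest solution outside $\overline{B_n(z)}$ tends to zero as $n\to\infty$. So \eqref{subadd} gives
\begin{equation}\label{split}
U_K\le U_{K'}+\sum_{j\ge J}U_{K_j}\quad\text{in }\Omega .
\end{equation}

The functions $w_j=U_{K_j}\eta_j$ are continuous on $M$. They satisfy
$$
r_i^a\Big(\avg{B_i(z)}w_j^\tau\Big)^{1/\tau}\le C2^{-a|i-j|}e_j .
$$
For $i\le j+1$ this is Lemma \ref{test}(b), and for $i\ge j+2$ it follows from \eqref{far}. Put $g_1=(\sum_{j\geq J} w_j)^{1/a}$. By Minkowski's inequality, \eqref{dyadic} and \eqref{conv}, $I_1g_1(z)<\infty$.

We must also keep the curve away from $K$. Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,\frac14]$ and $\beta=1$ on $[\frac12,\infty)$. Let $\frac1s=\frac1p-\frac1Q$. By \eqref{hls},
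$$
\|\nabla V_j\|_s\le C\|f_j\|_p,\qquad|\{V_j>\tfrac14\}|\le C\|f_j\|_p^{pQ/a}.
$$
H\"older's inequality then gives
$$
\int|\nabla\beta(V_j)|\le C\|f_j\|_p^{p(Q-1)/a}\le Ce_j^{(Q-1)/a}r_j^{Q-1}.
$$
Hence $g_2=\sum_{j\geq J}|\nabla\beta(V_j)|$ satisfies $I_1g_2(z)\le C\sum e_j^{(Q-1)/a}<\infty$.

Apply Lemma \ref{curve} to $g_1+g_2$, and let $\gamma$ be the resulting curve. Since $\beta(V_j(z))=0$, each set $\{V_j\ge\frac12\}$ met by $\gamma$ contributes at least $1$ to $\int_\gamma g_2$. So $\gamma$ meets only finitely many of these sets. They are compact and do not contain $z$. Hence an initial arc of $\gamma$ avoids all of them and avoids $K'$. Apart from $z$, this arc lies in $\Omega$. On it $\eta_j\ge2^{-k}$ for all $j\geq J$, so \eqref{split} gives $U_K\le C+C\sum w_j$. The arc therefore has finite length for $U_K^{1/a}ds$. Since $U_K$ is the largest solution, no solution is complete.
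\end{proof}

\section{On the uniqueness of complete solutions}

\subsection{A lower bound for every complete solution}

\begin{proposition}\label{dominate}
Let $u$ be a complete solution of \eqref{model} in $\Omega$, and let $\mu\in\D$ be carried by $K$. Then $u\ge u_\mu$ in $\Omega$.
\end{proposition}

\begin{proof}
We may assume $\mu\neq0$. Let $w=(u_\mu-u)_+$ in $\Omega$ and $w=0$ on $K$. In $\Omega$ the function $w$ is locally Lipschitz, and $Lw\le0$.

We first show that $w$ is a difference of two potentials. By Lemma \ref{super}, $Lu_N\ge-u^q1_{\{u<N\}}$ on $M$. So
$$
L(u_\mu-u_N)\le\mu-u_\mu^q+u^q1_{\{u<N\}} .
$$
The sum of the last two terms is nonpositive on $\{u_\mu>u_N\}$. By \eqref{kato}, $L(u_\mu-u_N)_+\le\mu$. Letting $N\to\infty$, we get $Lw\le\mu$ on $M$. Hence $\widetilde\mu=\mu-Lw$ is a finite nonnegative measure, and $w=G\mu-G\widetilde\mu$. By (A3),
$$
|\nabla w|\le CI_1(\mu+\widetilde\mu)\quad\text{almost everywhere.}
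$$

On $\{w>0\}$ we have $u<u_\mu\le G\mu$. Since $G\mu$ has a positive lower bound, $u+1\le CG\mu$ there. Elsewhere in $\Omega$, $\nabla w=0$ almost everywhere. Test $Lw\le0$ with the cutoff $\xi_n$ of \eqref{cutoff}. Fubini's theorem and Lemma \ref{wolff} give
\begin{align*}
\int w\xi_n\le\int|\nabla w||\nabla\xi_n|&\le\frac Cn\int I_1(\mu+\widetilde\mu)\,(G\mu)^{1/a}dv\\
&=\frac Cn\int I_1\big((G\mu)^{1/a}\big)\,d(\mu+\widetilde\mu)\le\frac Cn\,\sup_MW\mu\cdot(\mu+\widetilde\mu)(M).
\end{align*}
Let $n\to\infty$ to conclude that $w=0$.
\end{proof}

\subsection{Small measures with large Wolff potentials}

\begin{lemma}\label{small}
Let $F$ be compact and negligible, and let $\epsilon,N>0$. There is a tame measure $\nu$ on $F$ such that
$$
\nu(M)\le\epsilon,\qquad\Ca\{x\in F:W\nu(x)<N\}\le2^p\epsilon .
$$
\end{lemma}

\begin{proof}
Let $\theta_j(x,y)=(1-d(x,y)/r_j)_+$ and $\theta_j\nu(y)=\int\theta_j(x,y)d\nu(x)$. Define
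$$
T_n\nu(x)=\sum_{j\le n}r_j^{-Q-1}\int\theta_j(x,y)\,(\theta_j\nu(y))^{1/a}dv(y),
$$
$$
\mathcal E_n(\nu)=\int T_n\nu\,d\nu=\sum_{j\le n}r_j^{-Q-1}\int(\theta_j\nu)^{1+1/a}dv .
$$
If $d(x,y)<r_j$, then $\theta_j\nu(y)\le\nu(B_{j-1}(x))$. If $d(x,y)<r_{j+2}$, then $\theta_j\nu(y)\ge\frac12\nu(B_{j+2}(x))$. Hence, with $\phi_j$ formed from $\nu$,
\begin{equation}\label{Tn}
c\sum_{2\le j\le n+2}\phi_j^{1/a}\le T_n\nu\le C_1W\nu .
\end{equation}
Put $\delta=1/(2C_1N)$. Among measures on $F$, maximize
$$
\nu(M)-\frac1q\int(G\nu)^qdv-\frac{\delta a}{a+1}\mathcal E_n(\nu).
$$
This functional is weakly upper semicontinuous. It tends to $-\infty$ as the mass grows, since $G\ge c>0$. So it has a maximizer $\nu_n$, and $\nu_n$ has finite energy. Let
$$
h_n=G\big((G\nu_n)^{q-1}\big)+\delta\,T_n\nu_n .
$$
The variations $(1+t1_E)\nu_n$ show that $h_n=1$ holds $\nu_n$-almost everywhere. Therefore $\nu_n$ is tame, and
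\begin{equation}\label{En}
\delta\,\mathcal E_n(\nu_n)\le\nu_n(M)\le\Ca(M).
\end{equation}
The variations $\nu_n+t\sigma$, $t\geq0$, show that $\int h_n\,d\sigma\ge\sigma(M)$ for every measure $\sigma$ on $F$ of finite energy. So $h_n\ge1$ on $F$ outside a set of capacity zero. Where also $W\nu_n<N$, \eqref{Tn} gives $G((G\nu_n)^{q-1})\ge\frac12$. Hence
$$
\Ca\{x\in F:W\nu_n(x)<N\}\le2^p\int(G\nu_n)^qdv\le2^p\nu_n(M).
$$

It remains to show that $\nu_n(M)\to0$. Let $\nu$ be a weak limit of a subsequence. Each $\mathcal E_m$ is weakly continuous, and $\mathcal E_m\le\mathcal E_n$ for $m\le n$. So \eqref{En} and \eqref{Tn} give $\int W\nu\,d\nu<\infty$. If $\nu\ne0$, there is a compact set $F'\subset F$ with $\nu(F')>0$ on which $W\nu$ is bounded. Given $x\in M$, let $y$ be a nearest point of $F'$. Whenever $B_j(x)$ meets $F'$, it lies in $B_{j-1}(y)$. Thus $W(\nu|_{F'})(x)\le CW\nu(y)$, and so $\nu|_{F'}\in\D$. This contradicts the negligibility of $F$.
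\end{proof}

\subsection{The uniqueness theorem}

\begin{theorem}\label{uniqueness}
Assume \eqref{wiener}. The following are equivalent.
\begin{itemize}
\item[(i)] Equation \eqref{main} has exactly one complete solution.
\item[(ii)] It has only finitely many complete solutions.
\item[(iii)] Condition \eqref{unique} holds.
\item[(iv)] There is $A$ such that $\Ca(K\cap B(x,r))\le A\Ca_*(K\cap B(x,2r))$ for all $x$ and $r$.
\end{itemize}
\end{theorem}

\begin{proof}
The implications (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(iv) are trivial.

\medskip\noindent
\emph{Proof that \textup{(iv)} implies \textup{(i)}.} First let $R=1$. Let $u$ be a complete solution and let $x\in\Omega$. Apply Lemma \ref{duality} to the sets $K\cap A_j(x)$, of which only finitely many are nonempty. The sum $\mu$ of the resulting measures belongs to $\D$. By Proposition \ref{dominate}, Lemma \ref{lower} and the subadditivity of $\Ca_*$,
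$$
u(x)\ge u_\mu(x)\ge c\sum_jr_j^{2-Q}\Ca_*(K\cap A_j(x))\ge c\sum_jr_j^{2-Q}\Ca_*(K\cap B_j(x)).
$$
By (iv) and \eqref{sumupper}, $u\ge c\,U_K$, with $c$ independent of $u$.

Now let $R$ be arbitrary. By Lemma \ref{reduce}, every complete solution satisfies $u+1\approx U_K+1$ with uniform constants. The function $U_K$ is complete, hence unbounded. So all complete solutions are at least $1$ on one fixed nonempty open set. By Lemma \ref{super} they have a common positive lower bound. It follows that
$$
\kappa=\inf\big\{u(x)/\widetilde u(x):\ x\in\Omega,\ \ u,\widetilde u\text{ complete solutions}\big\}
$$
is positive.

We finish with the convexity argument of \cite{MV1}. Put $\epsilon=\kappa/2$. For complete solutions $u$ and $\widetilde u$, let
$$
w=(1+\epsilon)u-\epsilon\widetilde u .
$$
Then $w\ge u/2$. By convexity, $(1+\epsilon)u^q\le w^q+\epsilon\widetilde u^q$, so $w$ is a supersolution. Also $u/2$ is a subsolution. A solution $u'$ between them is complete, and so $\kappa\widetilde u\le u'\le w$. This says that $u\ge\frac{\kappa+\epsilon}{1+\epsilon}\widetilde u$. Hence $\kappa\ge\frac{\kappa+\epsilon}{1+\epsilon}$, that is, $\kappa\ge1$. So any two complete solutions coincide. One exists by Theorem \ref{existence}.

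\medskip\noindent
\emph{Proof that \textup{(ii)} implies \textup{(iii)}.} Suppose that \eqref{unique} fails for $O$ and $E$. We construct infinitely many complete solutions, first for $R=1$.

\emph{Step 1. Choice of a cutoff.} There is $f\ge0$ with $Gf>1$ on $(K\cap O)\setminus E$ and $\|f\|_p^p<\Ca(K\cap O)$. Choose open sets with $\overline{O_1}\subset O_2$ and $\overline{O_2}\subset O$ such that
\begin{equation}\label{gap}
\|f\|_p^p<\Ca(K\cap O_1).
\end{equation}
The set $F=K\cap\overline{O_2}\cap\{Gf\le1\}$ is compact. It lies in $E$, so it is negligible. By Lemma \ref{small} there are tame measures $\nu_n$ on $F$, $n\geq1$, with
$$
\nu_n(M)\le2^{-n},\qquad\Ca\{x\in F:W\nu_n(x)<n\}\le2^{p-n}.
$$
The set $Z$ of points of $F$ at which $W\nu_n<n$ for infinitely many $n$ has capacity zero. Add to $f$ a nonnegative function of small norm whose potential is infinite on $Z$. We keep the name $f$ and leave $F$ unchanged. Then \eqref{gap} still holds, and
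\begin{equation}\label{inF}
K\cap\overline{O_2}\cap\{Gf\le1\}\subset F\setminus Z .
\end{equation}
Let $\eta=(1-Gf)_+^k$. By \eqref{gap}, the set $K\cap O_1\cap\{Gf<1\}$ has positive capacity. Let $\sigma\neq0$ be the capacitary measure of a compact subset of it. Then $\int\eta\,d\sigma>0$.

\emph{Step 2. The solutions.} The set $\mathcal O=\{Gf>1\}\cup(M\setminus\overline{O_2})$ is open. List the closed balls in $\mathcal O$ that have rational radius and center in a fixed countable dense set. Let $\sigma_n$ be the capacitary measure of the part of $K$ in the $n$th ball. For $t>0$ put
$$
\lambda_n=t\sigma+\sum_{i\le n}(\nu_i+\sigma_i),\qquad u^{(t)}=\lim_{n\to\infty}u_{\lambda_n}\quad\text{in }\Omega .
$$
The sequence increases, and its limit is a solution by \eqref{KO}.

We claim that $u^{(t)}$ is complete. By Lemma \ref{super}, it suffices to consider a rectifiable curve $\gamma$ in $\Omega$ that tends to a point $z\in K$.

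Suppose that $z\in\mathcal O$. For each large $j$, one of the listed balls lies between $B_{j+2}(z)$ and $B_j(z)$. Its measure $\sigma_i$ satisfies $\sigma_i(B_j(z))\ge\Ca(K\cap B_{j+2}(z))$. By \eqref{length} and \eqref{wiener}, $\gamma$ has infinite length.

Suppose that $z\notin\mathcal O$. Then $z\in F\setminus Z$ by \eqref{inF}, so $W\nu_n(z)\ge n$ for all large $n$. The terms of $W\nu_n(z)$ with $j<j_0$ are bounded independently of $n$, since $\nu_n(M)\le1$. By \eqref{length}, the length of $\gamma$ is at least $cn-C_\gamma$ for all large $n$. This proves the claim.

\emph{Step 3. The solutions are not all the same.} Define
$$
\mathcal J(u)=\int_{\Omega\cap O_1}(u+1)^q\eta\,dv .
$$
Let $\lambda_n'$ be the restriction of $\lambda_n$ to $\overline{O_2}$. On $\overline{O_2}$, each $\sigma_i$ is carried by $\{Gf>1\}$, where $\eta=0$. Hence $\int\eta\,d\lambda_n'\le t\sigma(M)+1$. By Lemma \ref{test}(a), $\int u_{\lambda_n'}^q\eta$ is bounded in $n$. The solution generated by $\lambda_n-\lambda_n'$ is bounded on $O_1$, uniformly in $n$, by \eqref{KO}. So \eqref{basic} gives $\mathcal J(u^{(t)})<\infty$.

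On the other hand, Lemma \ref{test}(a) gives $\int_Mu_{t\sigma}^q\eta\to\infty$ as $t\to\infty$. Outside $O_1$, the functions $u_{t\sigma}$ are uniformly bounded by \eqref{KO}. On $K\cap O_1$ we have $\eta=0$ almost everywhere, since the negligible set $E$ has volume zero. As $u^{(t)}\ge u_{t\sigma}$ in $\Omega$, it follows that $\mathcal J(u^{(t)})\to\infty$.

Thus $\mathcal J$ takes arbitrarily large finite values on complete solutions of \eqref{model}. By Lemma \ref{reduce}, the same is true for \eqref{main} with any $R$. So there are infinitely many complete solutions.
\end{proof}

\section{Geometric applications}

\subsection{Criteria in terms of Hausdorff measures}
Let $\cH^s$ and $\cH^s_\infty$ be the Hausdorff measure and content for the distance $d$.

\begin{corollary}\label{hausdorff}
\textup{(a)} Suppose that $K\cap B$ has $\sigma$-finite $\cH^a$ measure for some ball $B$ centered on $K$. Then \eqref{main} has no complete solution.

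\textup{(b)} Suppose that for each $z\in K$ there is $s>a$ such that
$$
\limsup_{r\to0}r^{-s}\,\cH^s_\infty\big(K\cap\overline{B(z,r)}\big)>0 .
$$
Then \eqref{main} has exactly one complete solution.
\end{corollary}

\begin{proof}
(a) If $\mu$ has finite energy, then $r^{-a}\mu(B(x,r))\to0$ for $\mu$-almost every $x$, by Lemma \ref{wolff}. By Egorov's theorem, such a measure vanishes on sets of finite $\cH^a$ measure. Hence $\Ca(K\cap B)=0$, and \eqref{wiener} fails.

(b) Suppose that $\cH^s_\infty(K\cap\overline{B(z,r)})\ge cr^s$. Frostman's lemma \cite{Ho}, after scaling the measure, gives $\mu$ on this set with $\mu(M)\approx r^a$ and $\mu(B(x,t))\le r^{a-s}t^s$ for all $x$ and $t$. Then $W\mu$ is bounded independently of $r$. By Lemma \ref{wolff}, a fixed multiple of $\mu$ is tame. Since $\mu$ vanishes on negligible sets, \eqref{masscap} gives
\begin{equation}\label{density}
\limsup_{r\to0}r^{-a}\Ca_*(K\cap B(z,r))>0\quad\text{for every }z\in K .
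\end{equation}
This implies \eqref{wiener}.

To check \eqref{unique}, let $0\leq f\in L^p$ satisfy $Gf\ge1$ on $(K\cap O)\setminus E$, with $E$ negligible. We have $\int_{B(z,r)}f^p=o(r^a)$ for all $z$ outside a set of zero $\cH^a$ measure. The proof of this in \cite[\S2.4.3]{EG} uses only (A1). The exceptional set has capacity zero, because $\Ca(B(x,r))\le Cr^a$.

Let $z\in K\cap O$ be a point outside the exceptional set, and suppose that $Gf(z)<1$. By (A3), for large $\Lambda$,
$$
G(x,y)\le(1+C/\Lambda)\,G(z,y)\quad\text{if }x\in B(z,r),\ y\notin B(z,\Lambda r).
$$
So there are $\Lambda$ and $\delta>0$ such that $G(f1_{B(z,\Lambda r)})\ge\delta$ on $(K\cap B(z,r))\setminus E$ for all small $r$. Then $\Ca_*(K\cap B(z,r))=o(r^a)$, contrary to \eqref{density}. Hence $Gf\ge1$ on $K\cap O$ outside a set of capacity zero, and $\Ca(K\cap O)\le\|f\|_p^p$. This proves \eqref{unique}.
\end{proof}

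\subsection{A Cantor set without uniqueness}

\begin{proposition}\label{cantor}
Every $M$ contains a Cantor set $K$ of Hausdorff dimension $a$ such that, for every $R$, equation \eqref{main} has infinitely many complete solutions in $M\setminus K$.
\end{proposition}

\begin{proof}
By (A1), for small $\lambda$ and $r$, each ball $B(x,r/2)$ contains at least $c\lambda^{-Q}$ points at mutual distances at least $4\lambda r$. Since $a<Q$, we can fix a small $\lambda$ and choose integers $1\le n_m\le c\lambda^{-Q}$ with $n_1\cdots n_m\approx m^a\lambda^{-ma}$. Start with a small closed ball. At step $m$, replace each ball of radius $r$ by $n_m$ closed balls of radius $\lambda r$ centered at such points. The limit set $K$ is totally disconnected, so its complement is connected. It has dimension $a$ and volume zero. Its natural probability measure $\mu$ satisfies
$$
\phi_j(z)\approx(1+j)^{-a}\quad\text{for all }z\in K .
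$$
Thus $\sum\phi_j^{2/a}$ is bounded on $K$, while $\sum\phi_j^{1/a}=\infty$ at every point of $K$.

By Lemma \ref{wolff}, a small multiple of $\mu$ is tame. By \eqref{length} and Lemma \ref{super}, $u_{t\mu}$ is a complete solution of \eqref{model} for every $t>0$. Integrating its equation gives $\int_\Omega(u_{t\mu}+u_{t\mu}^q)=t$. So $\int_\Omega(u+1)^q$ takes arbitrarily large finite values on complete solutions. By Lemma \ref{reduce}, this remains true for every $R$.
\end{proof}

The potential $G\mu$ of this measure is also complete, and $LG\mu=0$ in $\Omega$. On the round sphere, suitably scaled, $L$ is a multiple of the conformal Laplacian. So the same domain carries a complete scalar flat conformal metric and infinitely many complete conformal metrics of scalar curvature $-1$.

\subsection{The Yamabe equations}
On a Riemannian manifold of dimension $Q$, consider the conformal metrics $u^{2/a}g$. On a strictly pseudoconvex CR manifold of dimension $2n+1$, a quaternionic contact manifold of dimension $4n+3$, or an octonionic contact manifold, consider the contact forms $u^{2/a}\theta$. In these cases $Q$ equals $2n+2$, $4n+6$ and $22$ respectively. The scalar curvature is that of the Tanaka--Webster or Biquard connection. In the quaternionic case of dimension seven we assume, as usual, that this connection exists.

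In all four cases the length element is multiplied by $u^{1/a}$. The scalar curvatures $S$ and $S_u$ before and after the change satisfy
$$
-b\,\Delta u+Su=S_u\,u^q
$$
for a positive constant $b$ that depends only on the type of geometry and the dimension \cite{JL,Wa,SW}; see also \cite[Section 4.1]{MQ}. After $u$ is multiplied by a constant, the condition $S_u=-1$ becomes \eqref{main} with $R=S/b$.

\begin{theorem}\label{geometric}
Let $M$ be a closed connected manifold of one of these four types. The number of complete conformal metrics, or contact forms, of scalar curvature $-1$ on $\Omega$ is zero if \eqref{wiener} fails, one if \eqref{wiener} and \eqref{unique} hold, and infinite otherwise. All three cases occur on every such $M$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorems \ref{existence} and \ref{uniqueness}. The first case occurs when $K$ is a point, and the third occurs by Proposition \ref{cantor}. For the second, repeat the construction in that proposition with a constant number $n_m>\lambda^{-a}$. This gives an Ahlfors regular Cantor set of dimension greater than $a$, to which Corollary \ref{hausdorff}(b) applies.
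\end{proof}

We close with two examples. On a Riemannian $3$-manifold, $a=\frac12$. If the component of $z$ in $K$ is not a point, then $\cH^1_\infty(K\cap B(z,r))\ge cr$ for small $r$. So Corollary \ref{hausdorff}(b) gives the statement about $3$-manifolds in the introduction.

On a CR manifold of dimension $2n+1$, $a=n$. A closed Legendrian submanifold has finite $\cH^n$ measure, so its complement carries no complete contact form of Webster curvature $-1$. A closed $n$-dimensional submanifold that is nowhere tangent to $H$ is Ahlfors regular of dimension $n+1$, by the ball-box theorem \cite{NSW}. So its complement carries exactly one.

\end{document}
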